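\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathptmx}

\theoremstyle{plain}
\newtheorem{Thm}{\sc Theorem}[section]
\newtheorem{Theorem}[Thm]{\sc Theorem}
\newtheorem{Corollary}[Thm]{\sc Corollary}
\newtheorem{Proposition}[Thm]{\sc Proposition}
\newtheorem{Lemma}[Thm]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}

\renewcommand{\AA}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fS}{{\mathfrak S}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\EM}{EM}
\DeclareMathOperator{\CH}{CH}
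\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Rank $3$ rigid representations and\\ finite-dimensional Chow motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langer and Simpson showed that a rigid integral irreducible $\SL(3,\CC)$-local system on a smooth projective variety occurs, over some open subset, in the cohomology of a family of varieties. We show that it is cut out by an algebraic cycle over the whole base, and that the resulting Chow motive is dualizable and finite-dimensional in the sense of Kimura and O'Sullivan. The main step is the finite-dimensionality of hypergeometric motives of every rank. It also gives smooth projective surfaces whose motives are finite-dimensional but not of abelian type.
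\end{abstract}

\section{Introduction}

A local system $V$ on a smooth complex variety $X$ is \emph{of geometric origin} if, over some dense Zariski open subset, it is a direct factor of $R^if_*\CC$ for a smooth projective morphism $f$. Simpson \cite{Si} conjectured that rigid local systems on smooth projective varieties have this property. Katz \cite{Ka2} proved it on orbifold projective lines, and Corlette and Simpson \cite{CS} proved it in rank $2$. Langer and Simpson \cite[Theorem 1.3]{LS} proved it for irreducible representations into $\SL(3,\CC)$ which are \emph{integral}, meaning that their traces are algebraic integers. By Esnault and Groechenig \cite{EG}, cohomologically rigid local systems are integral. Meng and Wu \cite{MW} recently extended the rank $3$ theorem to quasi-privileged local systems.

This notion of geometric origin is weak in two ways: the family exists only over an open subset, and the projector onto $V$ is merely a map of local systems. Langer and Simpson \cite[\S 2.5]{LS} call $V$ \emph{strongly of geometric origin} if it is cut out of $Rf_*\CC$ by an algebraic cycle, for a proper morphism $f$ to the whole of $X$. (Since $V$ is a complex local system, we allow complex coefficients in cycles.) They point out that a general passage from the weak notion to the strong one would require at least the Hodge conjecture, and they leave the strong property open for the local systems in their theorem. We prove it, together with two further properties expected of the motive of a local system.

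\begin{Definition}\label{def-model}
Let $V$ be a local system of rank $n$ on a smooth variety $X$. A \emph{motivic model} of $V$ is an object $M$ of the triangulated category of motives $\DM(X)$, with Betti realization $V$, such that
\begin{enumerate}
\item $M$ is pure;
\item $M$ is dualizable;
\item $\bigwedge^{n+1}M=0$.
\end{enumerate}
\end{Definition}

Purity says that a shift of $M$ is a relative Chow motive in the sense of Corti and Hanamura \cite{CH}. Dualizability says that $M$ does not degenerate anywhere on $X$. The third condition is finite-dimensionality in the sense of Kimura and O'Sullivan \cite{Ki,AK}. It is an identity between cycles modulo rational equivalence. Our main result is the following.

\begin{Theorem}\label{thm-main1}
On a smooth complex projective variety $X$, the local system $V$ of any rigid integral irreducible representation $\pi_1(X,x)\to\SL(3,\CC)$ has a motivic model.
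\end{Theorem}

The first condition alone answers the question on strong geometric origin.

\begin{Corollary}\label{cor-strong}
For such a $V$ there are a smooth equidimensional variety $Z$, a projective morphism $f:Z\to X$ and an idempotent correspondence $\pi\in\CH_{\dim Z}(Z\times_XZ)_\CC$ whose image on $Rf_*\CC_Z$ is exactly a shift of $V$, over all of $X$.
\end{Corollary}

We keep the hypotheses of \cite{LS}, and we prove no new case of Simpson's conjecture in its weak form. Two further strengthenings of the conclusion remain open; see Remark \ref{rem-open}.

\medskip

Here is the plan of the proof. The results of \cite{LS} leave two kinds of local systems. Those of the first kind are obtained from abelian schemes and finite \'etale covers, and their motivic models come from standard facts. Those of the second kind are pulled back from hypergeometric local systems. They need not lie in the tensor category generated by abelian schemes, and the usual families for them degenerate over three points. We treat them in every rank.

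\begin{Theorem}\label{thm-main2}
Let $\cH$ be an irreducible hypergeometric local system of rank $n\ge2$ on $U=\PP^1-\{0,1,\infty\}$, with quasi-unipotent local monodromy. Let $g:S\to\PP^1$ be a morphism from a smooth connected variety whose image meets $U$. Let $V$ be a local system on $S$ whose restriction to $g^{-1}(U)$ is $g^*\cH\otimes\chi$, with $\chi$ of rank $1$ and finite order. Then $V$ has a motivic model.
\end{Theorem}

A Chow motive is \emph{of abelian type} if it lies in the thick rigid tensor subcategory generated by abelian varieties. Such motives are finite-dimensional \cite{Ki}. We know of no earlier example over $\CC$ of a finite-dimensional Chow motive which is not of abelian type.

\begin{Corollary}\label{cor-surface}
For $t\in\CC-\{0,1\}$, let $\Sigma_t$ be a smooth projective model of the surface
$$y^3=(1-x_1)(1-x_2)(1-x_3),\qquad x_1x_2x_3=t.$$
The Chow motive of $\Sigma_t$ is finite-dimensional. For $t$ outside a countable set it is not of abelian type.
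\end{Corollary}

Let us explain why the exterior power vanishes in Theorem \ref{thm-main2}. Euler's integral defines a motive $H$ on $\Gm$ realizing $\cH$. Put $d=n+1$ and regard $H^{\boxtimes d}$ as a motive on the diagonal torus of $\GL_d$. We write it as the parabolic restriction of an object $\Phi$ on $\GL_d$, given by an integral over matrices. By Springer theory, the fibre of $\Phi$ at a scalar matrix $t$ controls the sign part of an action of $\fS_d$ on $H_t^{\otimes d}$. This fibre is zero for $t\neq1$, because the integral reduces to one over the empty set. The Springer action is not given by the permutation cycles, so it remains to compare the two actions modulo rational equivalence. For this we show that $H^{\boxtimes d}$ has only scalar endomorphisms.

Several ideas are borrowed from the theory of $\ell$-adic sheaves. The description of hypergeometric sheaves as convolutions is due to Katz \cite{Ka1}. The factors of $\Phi$ are the simplest $\gamma$-sheaves of Braverman and Kazhdan \cite{BK}. The sign part of the Springer sheaf is used to detect exterior powers in the geometric Langlands correspondence \cite{FGV}. Over finite fields, exterior powers of Kloosterman sheaves have been related to Bessel functions on general linear groups \cite{Ze}.

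In Section \ref{sec-structure} we compute the endomorphisms and extend the motive across the singular points. Theorem \ref{thm-main2} is proved in Section \ref{sec-finite}. Theorem \ref{thm-main1} and the two corollaries are deduced in Section \ref{sec-cor}.

\subsection{Notation}

Varieties are quasi-projective over $\CC$, and points are not necessarily closed. We write $A\langle r\rangle=A(r)[2r]$. If $a:Z\to\Spec\CC$ is the structure map, then $\int_ZA$ denotes $a_!A$. On an algebraic group with multiplication $m$ we put $A*B=m_!(A\boxtimes B)$; the unit of this convolution is $\delta_1$. An object is \emph{built from} a list of objects if it is a successive extension of them.

All variations of Hodge structure (VHS) are polarizable. As in \cite{LS}, \emph{weight one} means that the Hodge types lie in $\{(1,0),(0,1)\}$, and \emph{type $(1,1,1)$} means that there are three consecutive Hodge numbers, all equal to $1$. The structure of complex VHS on an irreducible local system is unique up to a shift of types \cite[Proposition 1.13]{De3}. The \emph{conjugates} of a local system are its images under automorphisms of the coefficient field $\CC$.

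\section{Preliminaries}

\subsection{Motives}

Let $\DM(S)$ be the triangulated category of constructible motives over $S$ with complex coefficients \cite{Ay1,CD}, with unit $\one$. We use the following results.

\begin{enumerate}
\item[(M1)] These categories are idempotent complete and satisfy Galois descent. They have the six operations, with the usual base change, projection, localization, purity and homotopy invariance properties. The Betti realization commutes with the operations \cite{Ay2}. An isomorphism over a point spreads out to a dense open subset of its closure. A motive vanishes if its restrictions to all points vanish, and this can be tested on \'etale neighbourhoods.

\item[(M2)] On a smooth connected variety, $\End(\one)=\CC$ and $\Hom(\one,\one(a)[b])=0$ for $a<0$. If $f_i:Z_i\to S$ are projective and the $Z_i$ are smooth of pure dimension $m$, then
$$\Hom(f_{1*}\one,f_{2*}\one)=\CH_m(Z_1\times_SZ_2)_\CC ,$$
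compatibly with composition and with restriction to open subsets of $S$ \cite{Ji}.

\item[(M3)] There is a weight structure on $\DM(S)$ \cite{He,Bo2}. The functors $f^*,f_!$ preserve weights $\le0$, and $f_*,f^!$ preserve weights $\ge0$. The objects of weight $0$ are the direct factors of finite sums of objects $f_*\one_Z\langle r\rangle$, with $f$ projective and $Z$ smooth \cite{Ji}. Their shifts are the \emph{pure} objects.

\item[(M4)] If $a:\cA\to S$ is an abelian scheme over a smooth variety, then $a_*\one$ has a direct factor $h^1(\cA)$ with realization $R^1a_*\CC[-1]$. It is an additive functor of $\cA$, and $\bigwedge^m(h^1(\cA)[1])=0$ for large $m$ \cite{DeMu,Ku,AHP}.
\end{enumerate}

A local system with finite monodromy on a smooth variety defines an Artin motive, which is dualizable of weight $0$. We denote it by the same letter. For $\kappa\in\QQ/\ZZ$, let $\cK_\kappa$ be the rank $1$ local system on $\Gm$ with \emph{exponent} $\kappa$ at $0$, that is, with monodromy $\exp(2\pi\sqrt{-1}\kappa)$. Its pullback by a function $u$ is written $\cK_\kappa(u)$. The power maps of $\Gm$ induce isomorphisms on its motive, so
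\begin{equation}\label{eq-kummer}
\int_{\Gm}\one=\one[-1]\oplus\one\langle-1\rangle,\qquad \int_{\Gm}\cK_\kappa=0\quad\hbox{for }\kappa\ne0 .
\end{equation}

\begin{Lemma}\label{lem-generic}
Let $S$ be smooth and connected, and let $M\in\DM(S)$ be dualizable, with realization a local system of rank $n$. If some $\bigwedge^mM$ vanishes on a dense open subset, then $\bigwedge^{n+1}M=0$ on $S$.
\end{Lemma}

\begin{proof}
Put $A=\bigwedge^mM$, and let $Z$ be the complement of the largest open subset on which $A$ vanishes. Suppose $Z\ne\emptyset$. After shrinking $S$, we may assume that $i:Z\to S$ is a nonempty smooth subvariety with trivial normal bundle of positive rank. The map $i^!A\to i^*A$ is invertible because $A$ is supported on $Z$. Since $A$ is dualizable, this map is the tensor product of $i^*A$ with $i^!\one\to i^*\one$. The latter is the Euler class of the normal bundle, so it is zero. Hence $i^*A=0$, a contradiction.

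Thus the antisymmetrizer $a_m$ of $M^{\otimes m}$ is zero. The realization shows that $m>n$ and that the identity of $M$ has trace $n$. The trace of $a_k$ over the last factor is therefore $\frac{n-k+1}{k}a_{k-1}$. Descending induction gives $a_{n+1}=0$ (compare \cite[\S 9.1]{AK}).
\end{proof}

\subsection{Clean extensions}

Let $S$ be a smooth variety and $\bar f:\bar Y\to S$ a morphism. Let $j:Y\to\bar Y$ be an open subset such that $f=\bar fj$ is smooth of relative dimension $r$, and let $L$ be a rank $1$ local system of finite order on $Y$.

\begin{Definition}
A point $y\in\bar Y-Y$ is \emph{nonresonant over $S$} if $(\bar Y,Y,L,y)$ has a common \'etale neighbourhood over $S$ with a quadruple $(\bar Y',Y',L',y')$ of the following kind. The group $\Gm$ acts on $\bar Y'$ over $S$ and preserves $Y'$, the point $y'$ lies in the fixed locus, and the pullback of $L'$ by the action is $\cK_\kappa\boxtimes L'$ with $\kappa\ne0$. We call $\kappa$ the exponent of the action.
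\end{Definition}

\begin{Example}\label{ex-nc}
Suppose that near $y$ the map $\bar f$ is smooth, $\bar Y-Y$ is a relative normal crossing divisor, and $L$ has nontrivial monodromy around a branch through $y$. Then $y$ is nonresonant. Indeed, \'etale locally $L$ is a product of factors $\cK_{\kappa_i}(z_i)$ on an open subset of $S\times\AA^r$, and we can scale the coordinate of that branch.
\end{Example}

\begin{Lemma}\label{lem-clean}
Assume that all points of $\bar Y-Y$ are nonresonant over $S$. Then $j_!(L\otimes f^*A)\to j_*(L\otimes f^*A)$ is an isomorphism for every $A\in\DM(S)$. If moreover $\bar f$ is proper, then $f_!L\cong f_*L$ is dualizable and of weight $0$.
\end{Lemma}

\begin{proof}
We must show that $B=j_*(L\otimes f^*A)$ vanishes at each boundary point, so we may assume that $\Gm$ acts as in the definition. By smooth base change, the pullback of $B$ by the action is $\cK_\kappa\boxtimes B$. On the fixed locus $Z$ this gives $\one\boxtimes B|_Z\cong\cK_\kappa\boxtimes B|_Z$. Integrating over $\Gm$ and using (\ref{eq-kummer}), we get $B|_Z=0$.

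Now let $\bar f$ be proper. Then $f_!L\cong f_*L$ has weight $0$ by (M3). We have
$$\underline{\Hom}(f_!L,A)=f_*(L^\vee\otimes f^*A)\langle r\rangle .$$
The first assertion applies also to $L^\vee$, so we may replace $f_*$ by $f_!$ on the right. By the projection formula, $\underline{\Hom}(f_!L,\one)\otimes A\to\underline{\Hom}(f_!L,A)$ is then invertible for all $A$. This is dualizability.
\end{proof}

\subsection{Exponential motives}

We need a substitute for additive characters. The construction is that of \cite{KS,GP}, and we prove the few properties that we use. Let $p:S\times\AA^1\to S$ be the projection, and let $\EM(S)$ be the Verdier quotient of $\DM(S\times\AA^1)$ by $p^*\DM(S)$. The functors $f^*$ and $f_!$ pass to the quotient. So does additive convolution along $\AA^1$, which we denote by $\otimes$. Base change, localization and the projection formula remain valid.

Direct image by the zero section $i$ is a tensor functor $\DM(S)\to\EM(S)$ commuting with $f^*$ and $f_!$. We omit it from the notation. For a function $\phi$ on $S$, let $e^\phi\in\EM(S)$ be the unit motive on the graph of $\phi$. Then $e^\phi\otimes e^{\phi'}=e^{\phi+\phi'}$.

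\begin{Lemma}\label{lem-exp}
\begin{enumerate}
\item An object of $\EM(S)$ vanishes if its restrictions to all points vanish.
\item For $A,B\in\DM(S)$ we have
$$\Hom_{\EM}(A,B)=\Hom_{\DM}(A,B)\oplus\Hom_{\DM}(A,B(-1)[-1]).$$
In particular $\DM(S)\to\EM(S)$ is faithful.
\item Let $f:Z\to S$ be a torsor under a vector bundle of rank $r$, and let $\phi$ be affine-linear on its fibres. Then $f_!e^\phi$ is supported on the closed subset over which $\phi$ is constant on the fibres, and there it equals $e^\phi\langle-r\rangle$.
\item For $\kappa\ne0$, the Gauss motive $\int_{\Gm}\cK_\kappa(b)\otimes e^{-b}$ is invertible.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $A\in\DM(S\times\AA^1)$, let $A^\flat$ be the fibre of $A\to p^!p_!A$. Since $p_!p^!$ is the identity, $p_!A^\flat=0$. So $A^\flat$ has no nonzero maps to $p^*\DM(S)$, and $\Hom_{\EM}(A,B)=\Hom_{\DM}(A^\flat,B)$. In particular $A$ is zero in $\EM(S)$ if and only if $A^\flat=0$. The formation of $A^\flat$ commutes with base change, which gives (1).

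For $A\in\DM(S)$, the object $i^*(i_*A)^\flat$ is the fibre of the map $A\to A\langle1\rangle$ given by the Euler class of the trivial line bundle. It is therefore $A\oplus A(1)[1]$, which gives (2).

Over a point where $\phi$ is not constant, $\phi_!\one$ is a constant motive on $\AA^1$. So (3) follows from (1) and localization.

For (4), multiply by $\int_{\Gm}\cK_{-\kappa}(c)\otimes e^c$ and put $b=rc$. The product is the integral of $\cK_\kappa(r)\otimes e^{c(1-r)}$ over $\Gm^2$. By (\ref{eq-kummer}) we may add the divisor $c=0$ to the domain. Then (3) gives $\one\langle-1\rangle$.
\end{proof}

We write $A\sim B$ if $A\cong B\otimes P$, where $P$ is pulled back from an invertible object of $\EM(\Spec\CC)$.

\subsection{The Springer action}\label{subsec-springer}

Let $G=\GL_d$ and $T=\Gm^d$. Let $\tilde G$ be the variety of pairs $(g,F)$, where $F$ is a complete flag in $\CC^d$ preserved by $g\in G$. It is smooth of dimension $d^2$. Let $p:\tilde G\to G$ be the projection, and let $q:\tilde G\to T$ record the eigenvalues of $g$ on the graded pieces of $F$. For $\Phi\in\EM(G)$ put
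$$R(\Phi)=q_!p^*\Phi\in\EM(T).$$
Let $\Delta:U\to T$ be the diagonal map, where $U=\Gm-\{1\}$.

\begin{Lemma}\label{lem-springer}
The object $R(\Phi)$ has an $\fS_d$-equivariant structure with the following property. If $\Phi$ vanishes on the scalar matrices $t\in U$, then the antisymmetrizer acts by zero on $\Delta^*R(\Phi)$.
\end{Lemma}

Here an equivariant structure on $A$ just means a family of isomorphisms $w^*A\cong A$ satisfying the cocycle condition.

\begin{proof}
Put $\cS=(p,q)_*\one\in\DM(G\times T)$, so that $R(\Phi)=\mathrm{pr}_{T!}(\mathrm{pr}_G^*\Phi\otimes\cS)$. Over the regular semisimple locus $G^{\rm rs}$, the map $(p,q)$ is a closed immersion with $\fS_d$-stable image. So $\cS$ is equivariant there.

By (M2), the morphisms between two $\fS_d$-translates of $\cS$ form the group $\CH_{d^2}$ of a closed subset of $\tilde G\times_G\tilde G$. The relative position of the two flags cuts $\tilde G\times_G\tilde G$ into irreducible pieces of dimension $d^2$, each of which meets the preimage of $G^{\rm rs}$. The complement of that preimage thus has dimension $<d^2$, and restriction to $G^{\rm rs}$ is bijective on these groups of morphisms. Hence the equivariant structure extends uniquely to $\cS$, and it induces one on $R(\Phi)$.

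Let $\cS'$ be the sign factor of the pullback of $\cS$ to $G\times U$. It suffices to show that $\cS'$ vanishes at every point $(g,t)$ with $g\ne t$. The fibre of $(p,q)$ at such a point is empty, or is the Springer fibre of the unipotent matrix $g/t$. Using Jordan form over the residue field, this fibre is paved by affine spaces \cite{Sp}. So the restrictions of $\cS$ and of its factor $\cS'$ to the point are sums of objects $\one\langle-a\rangle$. By spreading out, it is enough to check the vanishing in the Betti realization.

There our action is Lusztig's form of the Springer action \cite{Lu}. The total cohomology of the Springer fibre of Jordan type $\mu$ is the representation induced from the trivial representation of the Young subgroup $\fS_\mu$ \cite{BM}. It contains the sign representation only if $\mu=(1,\dots,1)$, that is, only if $g=t$.
\end{proof}

\section{Structure of hypergeometric motives}\label{sec-structure}

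Fix $n\ge2$ and $\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n\in\QQ/\ZZ$ with $\alpha_i\ne\beta_j$ for all $i,j$. Put $\gamma_i=\beta_i-\alpha_i$ and $\gamma=\sum\gamma_i$. On $Y_0=(\Gm-\{1\})^n$ consider the function $t=x_1\cdots x_n$ and the local system
$$L=\bigotimes_{i=1}^n\cK_{\alpha_i}(x_i)\otimes\cK_{\gamma_i}(1-x_i).$$
The \emph{hypergeometric motive} is
$$H=t_!L[n-1]=(h_1*\cdots*h_n)[n-1]\in\DM(\Gm),$$
where $h_i$ is the extension by zero of $\cK_{\alpha_i}(x)\otimes\cK_{\gamma_i}(1-x)$ to $\Gm$.

We recall the classical facts about its realization; see \cite[Theorems 5.3.1 and 8.4.2]{Ka1} and \cite[\S 3]{BH}. Over $U$ it is an irreducible local system $\cH$ of rank $n$. Its exponents are the $\alpha_i$ at $0$ and the $-\beta_i$ at $\infty$, with one Jordan block for each eigenvalue. Its monodromy at $1$ is a nontrivial pseudo-reflection with exponents $0,\dots,0,\gamma$. Conversely, by Levelt's theorem, every irreducible local system of rank $n$ on $U$ with quasi-unipotent local monodromy and a pseudo-reflection at $1$ arises in this way. These are the local systems of Theorem \ref{thm-main2}.

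Let $\bar Y_0\subset(\PP^1)^n\times\PP^1$ be the closure of the graph of $t$. Suppose that two coordinates $x_i,x_j$ lie in $\{0,\infty\}$ at a point $y\in\bar Y_0$. Put $\kappa_i=\alpha_i$ if $x_i=0$ and $\kappa_i=\beta_i$ if $x_i=\infty$, and similarly for $j$. \'Etale locally at $y$ we may forget the divisors $x_i=1$ and $x_j=1$, and replace the $i$-th and $j$-th factors of $L$ by $\cK_{\kappa_i}(x_i)$ and $\cK_{\kappa_j}(x_j)$. The action
\begin{equation}\label{eq-action}
(x_i,x_j)\longmapsto(\lambda x_i,\lambda^{-1}x_j)
\end{equation}
preserves $t$ and fixes $y$. On the modified local system it has exponent $\kappa_i-\kappa_j$.

\begin{Proposition}\label{prop-end}
For every $d\ge1$, the endomorphism ring of $H^{\boxtimes d}$ in $\EM(\Gm^d)$ is $\CC$.
\end{Proposition}

\begin{proof}
Consider a point of $\bar Y_0-Y_0$ over $\Gm$. Either $x_i=0$ and $x_j=\infty$ for some $i,j$, or all coordinates are in $\Gm$ and one of them equals $1$. By (\ref{eq-action}) in the first case and Example \ref{ex-nc} in the second, the point is nonresonant over $\Spec\CC$. The same then holds on the $d$-fold product. Writing $\tau:Y_0^d\to\Gm^d$ for the product of the maps $t$, we get $\tau_!L^{\boxtimes d}\cong\tau_*L^{\boxtimes d}$ from the first assertion of Lemma \ref{lem-clean}.

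Use $\tau_!$ in the source and $\tau_*$ in the target. Since $Y_0^d$ is smooth of dimension $nd$, adjunction and base change give
\begin{equation}\label{eq-end}
\Hom_{\DM}\bigl(H^{\boxtimes d},H^{\boxtimes d}(a)[b]\bigr)=\Hom_{\DM}\bigl(Q^{\otimes d},\one\langle-nd\rangle(a)[b]\bigr),
\end{equation}
where $Q$ is the integral of $L(x')\otimes L(x)^\vee$ over $Y_0\times_{\Gm}Y_0$.

To compute $Q$, put $x_i'=r_ix_i$, so that the equation becomes $r_1\cdots r_n=1$. Then $Q$ is the fibre at $1$ of $Q_1*\cdots*Q_n$, where $Q_i\in\DM(\Gm)$ is obtained by integrating
$$\cK_{\alpha_i}(r)\otimes\cK_{\gamma_i}\Bigl(\frac{1-rx}{1-x}\Bigr)$$
over $x\ne0,1,1/r$. For $r\ne1$, the function $(1-rx)/(1-x)$ identifies the domain with $\Gm-\{1,r\}$. So by (\ref{eq-kummer}) we have $Q_i=(\cK_{\alpha_i}\oplus\cK_{\beta_i})[-1]$ away from $r=1$. At $r=1$ the fibre is $\int_{\Gm-\{1\}}\one$. Hence $Q_i$ is built from one copy of $\delta_1\langle-1\rangle$ and from shifts of $\delta_1$, $\cK_{\alpha_i}$ and $\cK_{\beta_i}$.

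We have $\cK_\kappa*\cK_{\kappa'}=\cK_\kappa\otimes\int_{\Gm}\cK_{\kappa'-\kappa}$. So a convolution of $k\ge1$ objects $\cK_\kappa$ involves only twists $(-c)$ with $c\le k-1$. It follows that $Q$ is built from one copy of $\one\langle-n\rangle$ and from shifts of objects $\one(-c)$ with $c<n$. Then $Q^{\otimes d}$ is built from one copy of $\one\langle-nd\rangle$ and from shifts of $\one(-c)$ with $c<nd$.

By (M2), the group (\ref{eq-end}) has dimension at most $1$ for $a=b=0$, and vanishes for $a=-1$. We conclude by Lemma \ref{lem-exp}(2).
\end{proof}

Next we extend the motive across the singular points.

\begin{Proposition}\label{prop-extension}
Let $g:S\to\PP^1$, $\chi$ and $V$ be as in Theorem \ref{thm-main2}, and put $S^\circ=g^{-1}(U)$. There are a smooth morphism $f:Y_S\to S$ extending $Y_0\times_{\Gm}S^\circ$, and a local system $L_S$ on $Y_S$ extending $L\otimes\chi$, such that $f_!L_S\to f_*L_S$ is an isomorphism. The motive $M=f_!L_S[n-1]$ is pure and dualizable. It restricts to $g^*H\otimes\chi$ on $S^\circ$, and its realization is $V$.
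\end{Proposition}

\begin{proof}
\emph{Step 1. The family.}
Let $\bar Y$ be the blow-up of $\bar Y_0$ at $o=(1,\dots,1)$. Denote by $D_0$ the exceptional divisor and by $D_1$ the strict transform of the fibre $t=1$. Let $Y\subset\bar Y$ be the complement of the following closed sets:
\begin{enumerate}
\item[(a)] the points where at least two of the $x_i$ lie in $\{0,\infty\}$;
\item[(b)] the intersection $D_0\cap D_1$;
\item[(c)] the strict transforms of the divisors $x_i=1$.
\end{enumerate}
Over $U$, the variety $Y$ coincides with $Y_0$.

We claim that outside (a) and (b) the map $t$ is smooth and (c) is a relative normal crossing divisor. At a point not on $D_0$, choose $k$ with $x_k\ne1$, taking $x_k\in\{0,\infty\}$ if there is such a coordinate. Then $t$ and the $x_i$ with $i\ne k$ are local coordinates, and the claim follows.

Near $o$ we use the coordinates $z_i=x_1\cdots x_{i-1}(1-x_i)$. Then $1-t=\sum z_i$, and \'etale locally $L=\bigotimes\cK_{\gamma_i}(z_i)$. Up to renumbering the $z_i$, a chart of the blow-up is $z_n=u$, $z_i=uw_i$ for $i<n$. In this chart
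\begin{equation}\label{eq-chart}
1-t=uv,\qquad v=1+w_1+\dots+w_{n-1},\qquad L=\cK_\gamma(u)\otimes\bigotimes_{i<n}\cK_{\gamma_i}(w_i),
\end{equation}
with $D_0=\{u=0\}$ and $D_1=\{v=0\}$. This proves the claim along $D_0-D_1$.

\medskip
\emph{Step 2. The local system.}
The fibres of $Y$ over $0$, $\infty$ and $1$ are open subsets of $\bigcup\{x_i=0\}$, $\bigcup\{x_i=\infty\}$ and $D_0\cup D_1$, and they are reduced. The exponents of $L$ along their components are $\alpha_i$, $-\beta_i$, $\gamma$ and $0$ respectively. Each of these is an exponent of $\cH$ at the corresponding point of $\PP^1$.

Let $Y_S\subset\bar Y_S$ be obtained by base change to $S$. The variety $Y_S$ is smooth, and $S-S^\circ$ is a divisor. Consider a prime divisor of $Y_S$ over a component $D$ of $S-S^\circ$. By the preceding paragraph, the monodromy of $L\otimes\chi$ around it is an eigenvalue of the monodromy of $g^*\cH\otimes\chi$ around $D$. It is therefore trivial. So $L\otimes\chi$ extends to a local system $L_S$ on $Y_S$.

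If one of $0,\infty,1$ lies in $g(S)$, then a power of the monodromy of $\cH$ at that point is scalar, so this monodromy is semisimple. Consequently the $\alpha_i$ are distinct if $0\in g(S)$, the $\beta_i$ are distinct if $\infty\in g(S)$, and $\gamma\ne0$ if $1\in g(S)$.

\medskip
\emph{Step 3. All points of $\bar Y_S-Y_S$ are nonresonant over $S$.}
Outside (a) and (b) this is Example \ref{ex-nc}, because $\gamma_i\ne0$.

At a point of type (a) we use the action (\ref{eq-action}), on the invariant chart given by the affine lines centred at the values of $x_i$ and $x_j$. If both $0$ and $\infty$ occur among the coordinates, we can choose $i,j$ so that the exponent is $\alpha_i-\beta_j\ne0$. Otherwise the point lies over $t=0$ or $t=\infty$. The exponent is then $\alpha_i-\alpha_j$ or $\beta_i-\beta_j$, and it is nonzero by Step 2.

At a point of type (b), some $w_k$ in (\ref{eq-chart}) is invertible. So $u$, $v$ and the $w_i$ with $i\ne k$ are local coordinates, and \'etale locally we may drop the factor $\cK_{\gamma_k}(w_k)$. The action $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$ preserves $t$ and fixes the point. Its exponent is $\gamma\ne0$.

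In both cases the action is over $\PP^1$, so it lifts to the base change. The modified local system, twisted by $\chi$, extends as in Step 2. Its equivariance holds over $S^\circ$, hence everywhere, because an isomorphism of local systems on a dense open subset of a smooth variety extends.

Lemma \ref{lem-clean} now shows that $f_!L_S\cong f_*L_S$ and that $M$ is pure and dualizable. Its realization is dualizable, so it has locally constant cohomology sheaves. It agrees with $V$ on $S^\circ$, and therefore on $S$.
\end{proof}

\section{Finite-dimensionality of hypergeometric motives}\label{sec-finite}

\begin{Theorem}\label{thm-finite}
We have $\bigwedge^{n+1}(H|_U)=0$ in $\DM(U)$.
\end{Theorem}

\begin{proof}
Put $d=n+1$ and use the notation of Subsection \ref{subsec-springer}. Define objects of $\EM(\Gm)$ and $\EM(G)$ by
\begin{align*}
k_i^+&=\cK_{\alpha_i}(x)\otimes e^{x},& \Gamma_i^+&=\cK_{\alpha_i}(\det g)\otimes e^{\tr g},\\
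k_i^-&=\cK_{\beta_i}(x)\otimes e^{-1/x},& \Gamma_i^-&=\cK_{\beta_i}(\det g)\otimes e^{-\tr g^{-1}}.
\end{align*}
The convolution $k_i^+*k_i^-$ is the integral over $b\in\Gm$ of
$$\cK_{\alpha_i}(x)\otimes\cK_{-\gamma_i}(b)\otimes e^{-b(1-x)}.$$
It vanishes at $x=1$ by (\ref{eq-kummer}). For $x\ne1$, the substitution $b'=b(1-x)$ turns it into the product of $h_i$ with a Gauss motive. By Lemma \ref{lem-exp}(4),
\begin{equation}\label{eq-gauss}
k_1^+*\cdots*k_n^+*k_1^-*\cdots*k_n^-\sim H .
\end{equation}

Let $N\subset G$ be the group of upper triangular unipotent matrices, and put $\psi(u)=\sum u_{i,i+1}$. This is a homomorphism $N\to{\mathbb G}_a$. Let $\Psi\in\EM(G)$ be the extension by zero of $e^\psi$ from $N$, and set
$$\Phi=\Psi*\Gamma_1^+*\cdots*\Gamma_n^+*\Gamma_1^-*\cdots*\Gamma_n^- .$$

\begin{Lemma}\label{lem-restriction}
We have $R(\Phi)\sim H^{\boxtimes d}$.
\end{Lemma}

\begin{proof}
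For a flag $F$, let $B_F$ be its stabilizer and ${\mathfrak n}_F$ the space of nilpotent matrices preserving it.

We first show that $R(\Psi)\sim\delta_1$. This object is supported at $1\in T$, where it is the integral of $e^{\psi(u)}$ over the pairs $(u,F)$ with $u\in N\cap B_F$. Integrate first over $u$. By the Bruhat decomposition, $N\cap B_F$ is conjugate under $N$ to the intersection of $N$ with the stabilizer of a coordinate flag, and conjugation by $N$ preserves $\psi$. That intersection is an affine space on which $\psi$ is linear. Unless $F$ is in the open cell, it contains a simple root subgroup, so the integral vanishes by Lemma \ref{lem-exp}(3). Over the open cell $N\cap B_F=\{1\}$. Since this cell is an affine space, $R(\Psi)\sim\delta_1$.

Next we show that, for any $A\in\EM(G)$,
\begin{equation}\label{eq-horocycle}
R(A*\Gamma_i^\pm)\sim R(A)*(k_i^\pm)^{\boxtimes d}.
\end{equation}
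Consider the triples $(g,b,F)$ with $g\in G$ and $b\in B_F$. The object $R(A*\Gamma_i^+)$ is the direct image with proper supports of
$$A(g)\otimes\cK_{\alpha_i}(\det g^{-1}b)\otimes e^{\tr(g^{-1}b)}$$
under the map $\tau=q(b,F)$. For fixed $(g,\tau,F)$, the matrix $b$ runs through a torsor under ${\mathfrak n}_F$, and $\det b$ is constant. The function $\tr(g^{-1}b)$ is affine-linear on this torsor. It is constant if and only if $g^{-1}$ is orthogonal to ${\mathfrak n}_F$ for the trace form, that is, if and only if $g\in B_F$. In that case the eigenvalues of $g^{-1}b$ are the coordinates of $q(g,F)^{-1}\tau$. So Lemma \ref{lem-exp}(3) gives (\ref{eq-horocycle}) for $\Gamma_i^+$. For $\Gamma_i^-$ the exponent is $-\tr(b^{-1}g)$, and the same argument applies with $b^{-1}$ as the variable.

The lemma follows from (\ref{eq-gauss}) and (\ref{eq-horocycle}).
\end{proof}

\begin{Lemma}\label{lem-support}
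The object $\Phi$ vanishes on the scalar matrices $t\in U$.
\end{Lemma}

\begin{proof}
Let $\Omega\subset G$ be the set of matrices with $g_{i+1,i}=1$ for all $i$ and $g_{j,i}=0$ for $j>i+1$. Write elements of $N$ as $1+v$, with $v$ strictly upper triangular. In $\Psi*\Gamma_i^+$ we integrate $e^{\psi(u)}\otimes\Gamma_i^+(u^{-1}g)$ over $u\in N$. With $u^{-1}=1+v$, the part of the exponent which depends on $v$ is
$$\tr(vg)-\psi(v).$$
It vanishes identically if and only if $g\in\Omega$. So $\Psi*\Gamma_i^+$ is supported on $\Omega$. In $\Psi*\Gamma_i^-$, with $u=1+v$, the corresponding expression is $\psi(v)-\tr(g^{-1}v)$. So $\Psi*\Gamma_i^-$ is supported on $\Omega^{-1}$.

Since $\psi$ is a homomorphism, $\Psi*\Psi\sim\Psi$. Since trace and determinant are invariant under conjugation, $\Gamma_i^\pm*\Psi\cong\Psi*\Gamma_i^\pm$. Therefore
$$\Phi\sim(\Psi*\Gamma_1^+)*\cdots*(\Psi*\Gamma_n^+)*(\Psi*\Gamma_1^-)*\cdots*(\Psi*\Gamma_n^-).$$
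The fibre of the right side at a scalar $t$ is an integral over the solutions of
$$A_1\cdots A_n=t\,B_n\cdots B_1,\qquad A_i,B_i\in\Omega .$$
A product of $n$ matrices from $\Omega$ has entry $1$ in position $(n+1,1)$. So there are no solutions unless $t=1$.
\end{proof}

We can now finish the proof of the theorem. After multiplying $\Phi$ by an invertible object, we have $R(\Phi)\cong H^{\boxtimes d}$. Thus $H^{\boxtimes d}$ has two $\fS_d$-equivariant structures in $\EM(T)$: the one given by permuting the factors, and the one from Lemma \ref{lem-springer}. By Proposition \ref{prop-end} they differ by scalars. The cocycle conditions show that these scalars form a character of $\fS_d$.

By Lemmas \ref{lem-springer} and \ref{lem-support}, it follows that either the symmetrizer or the antisymmetrizer of the permutation action on $\Delta^*H^{\boxtimes d}=(H|_U)^{\otimes d}$ is zero in $\EM(U)$. By Lemma \ref{lem-exp}(2) it is zero in $\DM(U)$. The symmetrizer is not zero, because $\Sym^d\cH\ne0$. Hence the antisymmetrizer is zero.
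\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
The motive $M$ of Proposition \ref{prop-extension} is pure and dualizable, with realization $V$. By Theorem \ref{thm-finite}, $\bigwedge^{n+1}M$ vanishes on $S^\circ$. By Lemma \ref{lem-generic} it vanishes on $S$.
\end{proof}

\section{Corollaries}\label{sec-cor}

In this section $X$ is a smooth connected projective variety. We begin with the local systems which come from abelian schemes.

\begin{Proposition}\label{prop-abelian}
Let $V$ be an irreducible integral local system on $X$, all of whose conjugates underlie VHS of weight one. Then $V$ has a motivic model.
\end{Proposition}

\begin{proof}
The local system $V$ is defined over a number field. By \cite[Proposition 7.1 and Lemma 7.2]{LS}, it has a form $V_E$ over a CM field $E\subset\CC$ whose underlying $\QQ$-local system comes from a polarizable $\ZZ$-VHS of weight one. The Hodge decomposition is constructed separately on each factor $V_E\otimes_{E,\sigma}\CC$, so $E$ acts by endomorphisms of this VHS.

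By \cite[4.4.3]{De1} we have $V_E=R^1a_*\QQ$ for an abelian scheme $a:\cA\to X$, and $E$ acts through $\End(\cA)\otimes\QQ$. The given embedding of $E$ defines an idempotent of $E\otimes\CC$. Its image on $h^1(\cA)[1]$ is pure and dualizable, with realization $V$. We conclude by (M4) and Lemma \ref{lem-generic}.
\end{proof}

\begin{Proposition}\label{prop-so3}
Let $V$ be an integral $\SL(3,\CC)$-local system on $X$, all of whose conjugates underlie VHS. Suppose that the Zariski closure of its monodromy has identity component $\SO(3,\CC)$. Then $V$ has a motivic model.
\end{Proposition}

\begin{proof}
The normalizer of $\SO(3,\CC)$ in $\SL(3,\CC)$ is $\mu_3\times\SO(3,\CC)$. After twisting by a character of order dividing $3$, we may assume that the monodromy group lies in $\SO(3,\CC)=\PGL(2,\CC)$. By Selberg's lemma, its preimage in $\SL(2,\CC)$ has a torsion-free normal subgroup of finite index. This gives a finite \'etale cover $p:X'\to X$ with Galois group $\Theta$, and an irreducible $\SL(2,\CC)$-local system $W$ on $X'$, such that $p^*V=\End^0(W)$ and $\theta^*W\cong W$ for all $\theta\in\Theta$. These isomorphisms are unique up to scalars, and they induce the descent datum of $p^*V$.

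As in \cite[Proposition 3.7]{MW}, $W$ satisfies the hypotheses of Proposition \ref{prop-abelian}. It is integral because $(\tr W)^2=1+\tr p^*V$. The same formula shows that $\End^0$ is finite-to-one on $\SL(2,\CC)$-characters. So Simpson's $\CC^*$-action, which fixes each conjugate of $p^*V$, also fixes each conjugate of $W$. These conjugates are therefore VHS \cite[\S 4]{Si}, and being irreducible of rank $2$ they can be given weight one.

Let $W_E$, $\cA$ and the motivic model $M'$ of $W$ be constructed as in Proposition \ref{prop-abelian}. The local systems $\theta^*W_E$ and $W_E$ have the same character, so there is an $E$-linear isomorphism between them, unique up to $E^*$. On each complex factor it identifies two irreducible VHS with the same Hodge numbers, so it preserves the Hodge decomposition. It thus comes from a quasi-isogeny, and gives an isomorphism $\theta^*M'\cong M'$ which is well defined up to a scalar.

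The scalars cancel on $M'\otimes M'^\vee$. We obtain a descent datum on this motive and on its trace-free factor $M''$. Put $M=(p_*M'')^\Theta$. It is a direct factor of a Tate twist of the motive of the smooth projective $X$-scheme $\cA\times_{X'}\cA$, up to shift. So it is pure and dualizable. Its realization is $V$, and $p^*M=M''$. The vanishing of some exterior power is preserved by duals, tensor products and direct factors \cite{Ki,AK}, and can be checked after applying $p^*$. Lemma \ref{lem-generic} finishes the proof.
\end{proof}

\begin{Lemma}\label{lem-orbicurve}
Let $V$ be a rigid local system on $X$ with Zariski dense monodromy in $\SL(3,\CC)$. Suppose that some conjugate of $V$ is a VHS of type $(1,1,1)$. Then $V$ is of the form considered in Theorem \ref{thm-main2}, with $S=X$ and $n=3$.
\end{Lemma}

\begin{proof}
By \cite[Theorem 1.6]{LS}, the projective monodromy of a Zariski dense VHS of type $(1,1,1)$ factors through a fibration $X\to C$ onto an orbicurve. This applies to a conjugate of $V$, and hence to $V$. Let $h$ be the genus of $C$. Remove the orbifold points and one further point, and lift the projective representation to an $\SL(3,\CC)$-local system $W$ on the resulting open curve. Its local monodromies have finite order, so their conjugacy classes $C_i$ have dimension $0$, $4$ or $6$.

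A deformation of $W$ with fixed $C_i$ gives a deformation of the projective representation of $\pi_1(C)$. Its pullback to $X$ lifts to a deformation of $V$. Since $\pi_1(X)\to\pi_1(C)$ is surjective and $V$ is rigid, $W$ is rigid. Its deformation space is smooth of dimension $16(h-1)+\sum\dim C_i$, so this number is zero. If $h=1$, all $C_i$ are central and the projective monodromy is abelian, which is impossible. So $h=0$, and the nonzero dimensions are $(4,4,4,4)$ or $(6,6,4)$. Twisting $W$ by a character of finite order, we can remove the points with scalar monodromy.

In the first case put one of the four points at $\infty$, and twist so that the other three monodromies are pseudo-reflections. One step of Katz's algorithm \cite[Chapter 5]{Ka2}, using the double eigenvalue at $\infty$, lowers the rank to $3-2=1$. So $W$ is a middle convolution of a rank $1$ local system of finite order, and all its conjugates occur in $R^1$ of a family of cyclic covers of $\PP^1$. Then all conjugates of $V$ have weight one, contrary to the hypothesis.

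In the second case put the points at $0,\infty,1$ in this order, and twist so that the monodromy at $1$ is a pseudo-reflection. By Levelt's theorem $W$ becomes a hypergeometric local system $\cH$. Let $g:X\to\PP^1$ be the map to the coarse space of $C$. On $g^{-1}(U)$ the local systems $V$ and $g^*\cH$ are projectively isomorphic, and both have determinant of finite order. So they differ by a character of finite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main1}]
All conjugates of $V$ are rigid, so they underlie VHS \cite[Lemma 4.5]{Si}.

Suppose first that $V$ becomes reducible on a finite \'etale cover. Then all its conjugates are unitary by \cite[Lemma 3.4]{LS}. Since $V$ is integral, its monodromy is finite, and the associated Artin motive is a motivic model.

Otherwise the identity component of the Zariski closure of the monodromy acts irreducibly, so it is $\SO(3,\CC)$ or $\SL(3,\CC)$. The first case is Proposition \ref{prop-so3}. In the second case, an irreducible VHS of rank $3$ has type $(1,1,1)$ or can be given weight one. If all conjugates have weight one, we use Proposition \ref{prop-abelian}. If not, we use Lemma \ref{lem-orbicurve} and Theorem \ref{thm-main2}.
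\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-strong}]
By (M3), a shift of the motivic model is a direct factor of a finite sum of objects $f_{i*}\one\langle r_i\rangle$. Multiplying the sources by projective spaces and taking their disjoint union, we make it a direct factor of a single $f_*\one_Z\langle r\rangle$, with $Z$ smooth and equidimensional. By (M2) the projector is a cycle $\pi$. Now take the Betti realization.
\end{proof}

\begin{Remark}
By \cite{EG}, Theorem \ref{thm-main1} applies to every cohomologically rigid irreducible $\SL(3,\CC)$-local system. Its proof also applies to the quasi-privileged ones of Meng and Wu. Indeed, they are integral, their conjugates are VHS, and they are rigid when they are Zariski dense with a conjugate of type $(1,1,1)$ \cite[Proposition 3.1 and Theorem 4.1]{MW}.
\end{Remark}

\begin{proof}[Proof of Corollary \ref{cor-surface}]
Take $n=3$, $\alpha_i=0$ and $\beta_i=1/3$. Then $L^{\otimes2}$ is the local system for the parameters $\alpha_i=0$, $\beta_i=2/3$. Let $Y_t$ be the fibre of $Y_0$ at $t$, and let $\Sigma_t^\circ\to Y_t$ be the triple cover trivializing $L$. It is the open subset $y\ne0$ of our surface. By the blow-up formula we may assume that $\Sigma_t$ is a compactification of $\Sigma_t^\circ$. We have
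$$\int_{\Sigma_t^\circ}\one=\int_{Y_t}\one\ \oplus\ P,\qquad P=\int_{Y_t}(L\oplus L^{\otimes2}).$$
By Theorem \ref{thm-finite}, $P$ is finite-dimensional. By Proposition \ref{prop-extension} with $S=\{t\}$, the map which forgets supports on $\Sigma_t^\circ$ identifies $P$ with a direct factor of its target. This map factors through the motive $h(\Sigma_t)$, so $h(\Sigma_t)=P\oplus P'$.

The motive $P'$ is built from $\int_{Y_t}\one$ and the motive of the curve $\Sigma_t-\Sigma_t^\circ$. Since $Y_t$ is the complement of a curve in $\Gm^2$, it lies in the thick subcategory generated by Tate twists of smooth projective curves. As $P'$ has weight $0$, it is a direct factor of a sum of such twists \cite[Theorem 4.3.2 and Proposition 5.2.2]{Bo1}. So it is finite-dimensional \cite{Ki}, and so is $h(\Sigma_t)$.

For the last assertion we use Deligne's argument \cite[\S 7]{De2}. Over an open subset of $U$ the surfaces $\Sigma_t$ can be chosen in a smooth family, and $\cH$ is a complex sub-VHS of its second cohomology. It is an eigenspace of $\mu_3$ on the image of $H^2_c(\Sigma_t^\circ)$, so its fibres are stable under the Mumford--Tate groups.

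The monodromy of $\cH$ at $0$ is a unipotent Jordan block of size $3$. Hence $\cH$ has type $(1,1,1)$ by the monodromy theorem \cite{Sc}, and its connected monodromy group, being reductive, acts irreducibly. The monodromy at $1$ is a transvection because $\gamma=0$. As $\SO(3,\CC)$ contains no transvection, the connected monodromy group contains $\SL(3,\CC)$.

For $t$ outside a countable set, the Mumford--Tate group of $H^2(\Sigma_t)$ contains a subgroup of finite index of the monodromy. The image of its complex Lie algebra in $\End(\cH_t)$ then contains ${\mathfrak{sl}}(\cH_t)$. So this Lie algebra has a nonzero component of type $(2,-2)$. For a motive of abelian type, the Mumford--Tate group is a quotient of that of an abelian variety, and only the types $(1,-1)$, $(0,0)$ and $(-1,1)$ occur.
\end{proof}

\begin{Remark}\label{rem-open}
Theorem \ref{thm-main1} falls short of the best possible conclusion in two ways.

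First, \cite[\S 2.5]{LS} also asks whether $V$ occurs in a \emph{smooth projective} family over all of $X$. The proof gives such a family except in the case of Lemma \ref{lem-orbicurve}. There we obtain a dualizable motive, which occurs both in a smooth family (Proposition \ref{prop-extension}) and in a projective family (Corollary \ref{cor-strong}). We do not know whether one family can have both properties.

Second, the local system $\det V$ is trivial, so one would like the motive $\bigwedge^3M$ to be constant. We do not prove this. For the motives of Proposition \ref{prop-abelian} it is a case of the Hodge conjecture for Weil classes on abelian varieties.
\end{Remark}

\end{document}
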